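# On Sparsifiers for Graph Energies in Metric Spaces and Their Applications

Claude

*Autonomous unpublished manuscript*

## Abstract

Spectral sparsification replaces a weighted graph by a reweighted subgraph that preserves the energy $\sum w_{uv}(x_u-x_v)^2$ of every placement of the vertices on the line. Batson, Spielman and Srivastava showed that $O(n/\epsilon^2)$ edges suffice. Naor asked what remains of this theorem when the vertices are placed in a metric space and the energy is $\sum w_{uv}\,d(x_u,x_v)^p$. We determine exactly which metric spaces, and which classes of metric spaces, admit $(1\pm\epsilon)$-sparsifiers with $n\cdot\mathrm{poly}(1/\epsilon)$ edges. They are those in which every graph whose edges can be made short or long independently, with gap $1+\delta$, has average degree $\mathrm{poly}(1/\delta)$. In particular, the answer does not depend on $p$.

The characterization yields linear-size sparsifiers for doubling metrics, minor-free metrics and iterated $\ell_q$-sums, for every exponent. It gives the worst-case bound $\Theta(n\log N)$ for $N$-point metrics, and it rules out subquadratic sparsifiers for the Schatten classes $S_q$ with $q\neq2$. It also shows that about $k\sqrt m$ commodities are sufficient, and sometimes necessary, to represent a demand on $k$ terminals of an $m$-edge network under all choices of capacities.

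## 1 Introduction

Given a graph on $n$ vertices with edge weights $w$, a metric space $(X,d)$ and an exponent $p\ge1$, the *energy* of a placement $x\in X^n$ is $\sum_{uv}w_{uv}\,d(x_u,x_v)^p$. An *$\epsilon$-sparsifier* is a reweighted subgraph that preserves the energy of every placement within a factor $1\pm\epsilon$. For a two-point space this is the cut sparsifier of Benczúr and Karger [BK96]. For $X=\mathbb R$ and $p=2$ it is the spectral sparsifier of Spielman and Teng [ST11]. In both cases $O(n/\epsilon^2)$ edges suffice, by the theorem of Batson, Spielman and Srivastava [BSS12].

Other targets arise just as naturally. For finite $X$, the energy is the separation cost in metric labeling and 0-extension. For the shortest-path metric of a network, it is the cost of routing a multicommodity demand. For Banach spaces, it is the quantity measured by nonlinear spectral gaps [MN14].

In his survey of [BSS12], Naor [Nao12, section "Nonlinear notions of sparsification"] posed the problem of extending that theorem to non-Euclidean settings. He remarked that the spectral arguments seem inadequate for this. He also showed that a sparsifier for one exponent can fail badly for a larger one. Some hypothesis on the target is necessary, since no nontrivial $(1\pm\epsilon)$-sparsification works for all metrics at once. The question is which hypothesis is the right one.

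### 1.1 Our Results and Contributions

We work with an arbitrary class $\mathcal X$ of metric spaces, possibly a single space. One sparsifier must serve all its members. Let $s_p(n,\epsilon)$ be the least $s$ such that every weighted graph on at most $n$ vertices has an $\epsilon$-sparsifier with at most $s$ edges.

Call a simple graph $(V,E)$ *$\delta$-shattered* if the following holds for every $F\subseteq E$. There are a placement of $V$ in a member of $\mathcal X$ and a scale $r>0$ such that the edges of $F$ have length at most $r$ and all other edges have length at least $(1+\delta)r$. The *shattering density* $\rho(n,\delta)$ is the largest ratio $|E|/|V|$ of a $\delta$-shattered graph on at most $n$ vertices. Our main theorem says that this parameter governs the size of sparsifiers.

**Theorem 1.1.** *Let $\mathcal X$ be any class of metric spaces, and let $p\ge1$ and $n\ge2$.*

*(a) For $0<\epsilon\le1/8$, we have $s_p(n,\epsilon)\ge\epsilon\,n\,\rho(n,8\epsilon)$.*

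*(b) Let $R\ge1$ and $\alpha\ge0$, and suppose that $\rho(n,\delta)\le R\delta^{-\alpha}$ for all $\delta\in(0,1]$. Then for $0<\epsilon\le1$,*
$$s_p(n,\epsilon)\le C(p,\alpha)\cdot R\,n\,\epsilon^{-(\alpha+p+3)}.$$

No factor of $\log n$ or $\log R$ is lost, and the edge weights are arbitrary. Combining the two parts gives the characterization.

**Corollary 1.2.** *The following are equivalent, with all bounds uniform in $n$.*

1. *$\rho(n,\delta)\le\mathrm{poly}(1/\delta)$.*
2. *For some $p\ge1$, $s_p(n,\epsilon)\le n\cdot\mathrm{poly}(1/\epsilon)$.*
3. *For every $p\ge1$, $s_p(n,\epsilon)\le n\cdot\mathrm{poly}(1/\epsilon)$.*

We call such a class *sparsifiable*. The first condition involves one distance threshold and no weights, and it is usually easy to check. Table 1 lists the consequences.

| Target | Earlier bound | This paper (all $p$, error $\epsilon$) |
|---|---|---|
| Doubling or minor-free metrics | $O(n)$ edges, constant-factor error, $p<2$ | $O(n)$ |
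| One $N$-point metric | $O(n)$ edges, factor $O(\log N)$, $p=1$ | $\Theta(n\log N)$ in the worst case |
| Iterated $\ell_q$-sums of $\mathbb R$, total dimension $D$ | $\tilde O(nD)$, $p=1$ | $O(n)$ |
| Schatten class $S_q$, $q\ne2$ | — | $\Omega(n^2)$ |
| All edge lengths on one $m$-edge network | $O(n^2)$ | $O(n\sqrt{m\log\log m})$, and $\Omega(n\sqrt m)$ in the worst case |

*Table 1: Sparsifier sizes for fixed small $\epsilon$, fixed $p$, and fixed doubling dimension, excluded minor or list of exponents $q$. Precise statements are in Section 7.*

Our upper bound is existential. We do not claim a polynomial-time construction or an optimal exponent of $1/\epsilon$.

### 1.2 Comparison with Related Work

If $d^{p/2}$ embeds into Hilbert space, then [BSS12] gives a sparsifier whose error is the square of the distortion. The first two earlier bounds in Table 1 arise this way, from the embeddings in [Ass83, LMN05, Bou85]. This route cannot give error $1\pm\epsilon$ unless the distortion is close to 1. Jambulapati, Lee, Liu and Sidford [JLLS23] sparsify arbitrary sums of norms. Their theorem gives the third earlier bound, which depends on the dimension of the target.

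Brakensiek and Guruswami [BG25] characterized the sparsifiability of families of Boolean vectors by non-redundancy, up to logarithmic factors. Lovett, Meka and Wang [LMW26] reduced this loss, and Khanna, Putterman and Sudan [KPS26] developed a theory for real-valued families. These results are more general in scope, but they do not distinguish linear from near-linear size. For metric energies we make that distinction, using a parameter that does not involve $p$.

Reis and Rothvoss [RR20, RR26] obtained linear-size spectral and $\ell_1$ sparsifiers by repeated partial coloring. Basu, Kothari, Meka and Tudose [BKMT26] did so for abelian Cayley graphs. We use the same outer iteration. Their colorings come from volume estimates for specific convex bodies. Ours come from an encoding argument that uses only the triangle inequality and the shattering density.

### 1.3 Other Related Work

Constant-factor approximation of the energy of the complete graph is the subject of universal approximators [BGS07] and of expanders with respect to metric spaces [MN14]. Indyk and Wagner [IW22] compress finite metrics using hierarchies of nets, which we also use. Esperet, Harms and Kupavskii [EHK22] study short labels that decide approximate distance thresholds. Lemma 7.1 turns such labels into sparsifiers.

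**Organization.** Section 2 fixes notation and Section 3 outlines the proof. Section 4 proves the lower bound. Section 5 reduces the upper bound to a density lemma, which is proved in Section 6. Section 7 contains the applications, and Section 8 lists open questions.

## 2 Preliminaries

Logarithms are to base 2. The letters $C,c$ denote positive constants that depend only on $p$, unless stated otherwise. The *density* of a graph $(V,E)$ is $|E|/|V|$.

A *configuration* on a finite set $V$ is a pseudometric $d(u,v)=t\cdot d_X(x_u,x_v)$, where $X\in\mathcal X$, $x\in X^V$ and $t>0$. We write $d(e)=d(u,v)$ for a pair $e=uv$. Because configurations may be rescaled, we can take $r=1$ in the definition of shattering.

Let $\mathcal K(V)$ be the convex cone of finite sums $f=\sum_kd_k^p$ of $p$-th powers of configurations. By Minkowski's inequality, $f^{1/p}$ is a pseudometric for every $f\in\mathcal K(V)$.

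**Definition 2.1.** A simple graph $(V,E)$ is *$\tau$-flexible* if for every $\xi\in\{-1,1\}^E$ there are $f,g\in\mathcal K(V)$ such that, for all $e\in E$,
$$f(e)\le1,\qquad g(e)\le1,\qquad \xi_e\,(f(e)-g(e))\ge\tau .$$

Subgraphs of $\tau$-flexible graphs are $\tau$-flexible.

By the entropy bound on binomial sums, $\sum_{j\le\beta m}\binom mj$ is at most $2^{0.142m}$, $2^{0.47m}$ and $2^{0.812m}$ for $\beta=1/50$, $1/10$ and $1/4$, respectively. For real $D>0$ we also have
$$\sum_{j\le D}\binom Mj\le(3+3M/D)^D.\tag{1}$$
Indeed, the sum is at most $x^{-D}(1+x)^M$ for $x=D/(M+D)$. We put
$$\Phi(D,M)=D\log^2(3+3M/D).$$

A set of partial vectors $\mathcal P\subseteq\{0,1,*\}^M$ *shatters* a set of coordinates if every 0/1 pattern on those coordinates occurs in $\mathcal P$. The next fact is the disambiguation theorem of Alon, Hanneke, Holzman and Moran [AHHM21], with the dependence on $M/D$ made explicit. Appendix A recalls its proof.

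**Proposition 2.2.** *Suppose that $\mathcal P$ shatters no set of more than $D$ coordinates, where $D\ge1$. Then there are at most $2^{\Phi(D,M)}$ vectors in $\{0,1\}^M$ such that every member of $\mathcal P$ agrees with one of them on all its coordinates other than $*$.*

## 3 Our Techniques

### 3.1 From Sparsifiers to Flexible Graphs

We try to delete a constant fraction of the edges by a partial coloring. The coloring comes from a linear program with a sign vector as its objective, an idea of Eldan and Singh [ES18]. If the attempt fails for every sign vector, duality shows that differences of members of $\mathcal K(V)$ realize all sign patterns on many edges. After contracting along a suitable net, we obtain a dense flexible graph in which the weights have disappeared.

### 3.2 From Flexible Graphs to Shattered Graphs

Flexibility concerns sums of many configurations at many scales. Shattering concerns one configuration at one scale. To connect them, we show that every bounded $f\in\mathcal K(V)$ has an approximate description that is much shorter than the number of edges, unless the shattering density is large. Short descriptions cannot realize all sign patterns.

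We write $f$ as an integral of threshold indicators and sample from it, as in Maurey's empirical method [Pis81]. There are many samples, so we cannot describe every vertex in every sample. Instead, we describe a vertex only when it is far from its parent in a hierarchy of nets. The total number of such descriptions is linear.

Even stating which sample a description belongs to could cost $\log n$ bits. We avoid this by never identifying a sample globally. The encoder only says which descriptions that meet on a common edge belong together, and a spanning forest suffices for that.

## 4 The Lower Bound

*Proof of Theorem 1.1(a).* Put $\delta=8\epsilon$. Let $H$ be a $\delta$-shattered graph with $s\le n$ vertices and $M=s\rho(n,\delta)$ edges. We may assume that $M>0$. Take $\lfloor n/s\rfloor\ge n/(2s)$ disjoint copies of $H$ with unit weights, and consider any $\epsilon$-sparsifier. Its restriction to one copy is an $\epsilon$-sparsifier of that copy, because all other vertices can be placed at a single point.

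Let $F$ be the set of edges kept in this copy. Two-point placements show that each weighted degree is preserved within $1\pm\epsilon$. Hence the total new weight is at most $(1+\epsilon)M$. Now choose a configuration with $d\le1$ on $F$ and $d\ge1+\delta$ on the other edges. Comparing the two energies gives
$$(1+\epsilon)M\ge(1-\epsilon)(1+\delta)(M-|F|).$$
Since $(1+\epsilon)/(1-\epsilon)\le1+\delta/2$, we get $|F|\ge\delta M/4$. Summing over the copies gives at least $\delta n\rho(n,\delta)/8$ edges. ∎

## 5 Sparsifier Construction for General Metric Targets

We derive Theorem 1.1(b) from a single reduction step.

**Lemma 5.1.** *There are $C,c>0$ such that the following holds for all $\delta\in(0,1]$. A weighted graph with at most $n$ vertices and*
$$m\ge C\,n\,\delta^{-(p+3)}\max\{1,\rho(n,c\delta)\}$$
*edges has a $\delta$-sparsifier with at most $0.995m$ edges.*

*Proof of Theorem 1.1(b).* Put $\beta=\alpha+p+3$. For a suitable $C_1=C_1(p,\alpha)$, Lemma 5.1 applies with $\delta=(C_1Rn/m)^{1/\beta}$ whenever this number is at most 1. Let $q=0.995^{1/\beta}$. Apply the lemma repeatedly, with the current value of $m$, as long as $\delta\le(1-q)\epsilon/2$.

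Each step increases $\delta$ by a factor of at least $1/q$, so the errors sum to at most $\epsilon/2$. The final graph is therefore an $\epsilon$-sparsifier. It has at most $C_1Rn\,((1-q)\epsilon/2)^{-\beta}$ edges. ∎

### 5.1 The Analysis

Lemma 5.1 follows from three statements. In the first two, $(V,E,w)$ has at most $n$ vertices and $m\ge1$ edges of positive weight, and $B=200/\delta$.

**Lemma 5.2.** *Suppose that there is no $\delta$-sparsifier with at most $0.995m$ edges. Then there is a set $S\subseteq E$ with $|S|\ge m/4$ and the following property. For every $\xi\in\{-1,1\}^S$ there are $f,g\in\mathcal K(V)$ such that, for all $e\in S$,*
$$w_ef(e)\le B,\qquad w_eg(e)\le B,\qquad \xi_ew_e(f(e)-g(e))\ge1.\tag{2}$$

**Lemma 5.3.** *If $S$ has this property, then there is a $\tau$-flexible graph on at most $n$ vertices, with $\tau=1/(2\cdot4^pB)$, whose density is at least $|S|/(Cn\log B)$.*

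**Lemma 5.4.** *For $\tau\in(0,1]$, every $\tau$-flexible graph on at most $n$ vertices has density at most*
$$C\,\tau^{-(p+2)}\log^2(2/\tau)\cdot\max\{1,\rho(n,\tau/(50p))\}.$$

If the desired sparsifier does not exist, these lemmas give
$$m\le Cn\,\delta^{-(p+2)}\log^3(2/\delta)\max\{1,\rho(n,c\delta)\}.$$
Since $\log^3(2/\delta)=O(1/\delta)$, Lemma 5.1 follows. We prove the first two lemmas now and the third in Section 6.

### 5.2 Proof of Lemma 5.2

Let $\Lambda\subseteq\mathbb R^E$ be the closure of the set of vectors $\big(w_e(f(e)-g(e))\big)_{e\in E}$, where $f,g\in\mathcal K(V)$ and $\sum_ew_e(f(e)+g(e))\le1$. This set is compact, convex and symmetric. Put $h(y)=\max_{z\in\Lambda}\langle y,z\rangle$.

If $y\in[-1,1]^E$ and $h(y)\le\delta$, then the weights $w_e(1+y_e)$ form a $\delta$-sparsifier, and so do the weights $w_e(1-y_e)$. By our assumption, such a $y$ has fewer than $m/100$ coordinates of absolute value 1.

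Fix $\xi\in\{-1,1\}^E$. By the minimax theorem, the function
$$\langle\xi-(m/\delta)z,\ y\rangle$$
has a saddle point $(y,z)$, where $y$ maximizes over $[-1,1]^E$ and $z$ minimizes over $\Lambda$. The value is nonnegative, because $y=0$ is feasible. Optimality of $z$ gives $\langle y,z\rangle=h(y)$. Hence $(m/\delta)h(y)\le\langle\xi,y\rangle\le m$, so $h(y)\le\delta$. Optimality of $y$ gives $(m/\delta)z_e=\xi_e$ whenever $|y_e|<1$, and thus on all but $m/100$ edges.

Approximate $z$ by one of the vectors defining $\Lambda$ and scale by $2m/\delta$. This gives $f,g\in\mathcal K(V)$ with $\sum_ew_e(f(e)+g(e))\le2m/\delta$ that satisfy the last inequality of (2) on all but $m/100$ edges. By Markov's inequality, the first two inequalities fail on at most $m/100$ edges. So (2) holds outside a set $Q(\xi)$ of at most $m/50$ edges.

Some set $Q$ equals $Q(\xi)$ for at least $2^{0.858m}$ vectors $\xi$. These vectors have at least $2^{0.838m}$ distinct restrictions to $E\setminus Q$. This exceeds $\sum_{j\le m/4}\binom mj$. By the Sauer–Shelah lemma, they realize all sign patterns on some $S\subseteq E\setminus Q$ with $|S|>m/4$. ∎

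### 5.3 Proof of Lemma 5.3

Give each $e\in S$ the length $\ell_e=w_e^{-1/p}$. Let $D$ be the shortest-path metric of $(V,S)$, with infinite distances between components. Any $f,g$ satisfying (2) obey $f^{1/p},g^{1/p}\le B^{1/p}D$ on all pairs.

Define nested nets as follows. Put $N_j=V$ for all sufficiently negative $j$. Let $N_{j+1}$ be a maximal subset of $N_j$ whose pairwise distances exceed $2^{j+1}$. Every vertex is within distance $2^{j+1}$ of $N_j$.

Let $b=\lceil\log(4p\,4^pB)\rceil$ and $S_j=\{e\in S:2^j\le\ell_e<2^{j+1}\}$. For $e=uv\in S_j$, let $e'=u'v'$, where $u'$ and $v'$ are nearest points of $N_{j-b}$ to $u$ and $v$. Both $D(e)$ and $D(e')$ are at most $2^{j+2}$, and $D(u,u')+D(v,v')\le2^{j+2-b}$. The triangle inequality and the mean value theorem give
$$|f(e)-f(e')|\le pB\,2^{(j+2)p}\,2^{-b}\le2^{jp}/4,$$
and the same holds for $g$. Since $1/w_e\ge2^{jp}$, we obtain
$$\xi_e(f(e')-g(e'))\ge2^{jp}/2,\qquad f(e'),g(e')\le4^pB\,2^{jp}.$$

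The signs $\xi_e$ are arbitrary, so the pairs $e'$ with $e\in S_j$ are distinct and are not loops. They form a simple graph $H_j$ with $|S_j|$ edges. Let $V_j\subseteq N_{j-b}$ be the set of its endpoints. Dividing $f$ and $g$ by $4^pB\,2^{jp}$ shows that $H_j$ is $\tau$-flexible.

A minimal edge cover of $H_j$ partitions $V_j$ into stars with at least two vertices each. Every star has $D$-diameter at most $2^{j+3}$, so it contains at most one point of $N_{j+3}$. Therefore $|V_j|\le2|N_{j-b}\setminus N_{j+3}|$. A vertex belongs to this difference for at most $b+3$ values of $j$, and hence $\sum_j|V_j|\le2(b+3)n$. Since $\sum_j|S_j|=|S|$, some $H_j$ has density at least $|S|/(2(b+3)n)$. ∎

## 6 The Density of Flexible Graphs

This section establishes Lemma 5.4. Throughout, we set
$$\gamma=\frac{\tau}{50p},\qquad T=\frac{30000}{\tau^2},\qquad \lambda=T\Big(\frac{128}{\gamma}\Big)^p,\qquad \bar\rho=\max\{1,\rho(n,\gamma)\},\qquad \nu=5p+2 .$$

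### 6.1 The Analysis

We first pass to a subgraph with small nets, and then encode the members of $\mathcal K$ on that subgraph.

**Lemma 6.1.** *Every graph of density $\Delta>0$ has a connected subgraph $H=(U,E)$ of density at least $\Delta/2$ with the following property. There are subsets $U_0,\dots,U_L$ of $U$, with $U_0=U$ and $|U_L|=1$, such that for every $i$,*

- *$|U_i|\le C_0\,2^{-\nu i}|U|$, where $C_0\ge1$ depends only on $p$; and*
- *every vertex is within distance $2^i$ of $U_i$ in $H$.*

**Lemma 6.2.** *Let $H=(U,E)$ have this property, with $|U|\le n$ and $|E|=m$. There is a set $\mathcal Z\subseteq\mathbb R^E$ with*
$$\log|\mathcal Z|\le C\bar\rho\lambda|U|\log^2\Big(2+\frac{\lambda m}{\bar\rho|U|}\Big)$$
*such that the following holds. For every $f\in\mathcal K(U)$ with $f\le1$ on $E$, some $z\in\mathcal Z$ satisfies $|z_e-f(e)|\le\tau/3$ on all but $m/100$ edges.*

*Proof of Lemma 5.4.* Apply Lemma 6.1 to the flexible graph, and then Lemma 6.2 to its subgraph $H$. For $\xi\in\{-1,1\}^E$, take $f,g$ from Definition 2.1 and their approximations $z,z'\in\mathcal Z$. The sign of $z_e-z'_e$ equals $\xi_e$ on all but $m/50$ edges. Hence $2^m\le|\mathcal Z|^2\,2^{0.142m}$, and so $\log|\mathcal Z|\ge m/4$.

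With $x=m/(\bar\rho\lambda|U|)$, this gives $x\le4C\log^2(2+\lambda^2x)$. It follows that $x\le C'\log^2\lambda$. The lemma follows because $\lambda$ is a constant multiple of $\tau^{-(p+2)}$. ∎

### 6.2 Proof of Lemma 6.1

We use a potential in the style of Komlós and Szemerédi [KS96]. Put $\theta=1-1/\nu$ and $\psi(s)=2s-s^\theta$, so that $s\le\psi(s)\le2s$ for $s\ge1$. Choose a nonempty vertex set $U$ that maximizes the number of induced edges divided by $\psi(|U|)$. The induced graph $H$ has density at least $\Delta/2$. Write $u=|U|$.

Let $W\subseteq U$ have size $1\le s\le u/2$, and let it have $b$ neighbors in $U\setminus W$. Every edge of $H$ lies inside $U\setminus W$, or inside the union of $W$ and its neighbors. Maximality therefore gives $\psi(u)\le\psi(s+b)+\psi(u-s)$. Using the concavity of $s^\theta$, we deduce
$$2b\ge s^\theta+(u-s)^\theta-u^\theta\ge(2-2^\theta)s^\theta .$$
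So $b\ge\kappa s^\theta$, where $\kappa=1-2^{\theta-1}\in(0,1)$.

Let $s_r$ be the size of the ball of radius $r$ around a fixed vertex. While $s_r\le u/2$, we have $s_{r+1}\ge s_r(1+\kappa s_r^{-1/\nu})$. Since $(1+x)^{1/\nu}\ge1+(2^{1/\nu}-1)x$ on $[0,1]$, this gives
$$s_{r+1}^{1/\nu}\ge s_r^{1/\nu}+c,\qquad c=\kappa(2^{1/\nu}-1).$$
Thus for every $r$, either $s_r>u/2$ or $s_r\ge(c(r+1))^\nu$. In particular, any two balls of radius $\lfloor u^{1/\nu}/c\rfloor$ intersect. So $H$ is connected and has diameter at most $2u^{1/\nu}/c$.

Let $L$ be the least integer for which $2^L$ exceeds the diameter. Then $(c2^{L-2})^\nu\le u$. Let $U_i$ be a maximal set with pairwise distances at least $2^i$. Then $U_0=U$, $|U_L|=1$, and every vertex is within distance $2^i$ of $U_i$.

For $1\le i\le L$, the balls of radius $2^{i-1}-1$ around the points of $U_i$ are disjoint. Each has at least $\min\{u/2,(c2^{i-1})^\nu\}\ge(c2^{i-2})^\nu/2$ vertices. So we may take $C_0=2(4/c)^\nu$. ∎

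### 6.3 Proof of Lemma 6.2

Orient the edges arbitrarily. For $x\in U_i$ with $i<L$, fix a nearest vertex $\varphi_i(x)\in U_{i+1}$. For $v\in U$, put $v_0=v$ and $v_{i+1}=\varphi_i(v_i)$.

Fix $f=\sum_kd_k^p$ with $f\le1$ on $E$. Then $f^{1/p}$ is at most the graph distance in $H$. Hence, for $x\in U_i$ and $uv\in E$,
$$f(x,\varphi_i(x))\le2^{(i+1)p},\qquad f(u_i,v_i)\le2^{(i+2)p}.\tag{3}$$
Put $t_i=\gamma\,16^{-i}$ and
$$\lambda_i=T\,(2^{i+3}/t_{i+1})^p=\lambda\,2^{5pi}.$$

We describe an encoder, who knows $f$, and a decoder, who knows only $H$, the hierarchy and the parameters. The set $\mathcal Z$ will consist of the decoder's possible outputs.

#### 6.3.1 Random Sampling

Choose $r_{\max}>0$ so that all values of all $d_k$ are at most $t_Lr_{\max}$. For each $k$, independently draw a Poisson process on $(0,r_{\max}]$ with intensity $Tp\,r^{p-1}\,dr$. Each sampled point $r$ gives an *item*, namely the configuration $d=d_k/r$. Items coming from different sampled points are regarded as distinct.

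For $t\ge t_L$ and $x,y\in U$, the number of items with $d(x,y)>t$ is Poisson with mean
$$Tf(x,y)/t^p.\tag{4}$$

An *activation at level $i$* is a pair $(d,x)$, where $d$ is an item, $x\in U_i$ and $d(x,\varphi_i(x))>t_i$. Let $A_i$ be the number of such pairs. For an edge $e=uv$, let $K_{e,i}$ be the sum of three numbers:

- the number of level-$i$ activations at $u_i$;
- the number of level-$i$ activations at $v_i$;
- the number of items with $d(u_{i+1},v_{i+1})>t_{i+1}$.

Finally, let $Z_e^-$ and $Z_e^+$ count the items with $d(e)>1+5\gamma$ and $d(e)>1-4\gamma$, respectively.

**Claim 6.3.** *Some outcome of the sampling satisfies all of the following.*

1. *$A_i\le16C_0\lambda|U|\,2^{-i}$ for all $i<L$.*
2. *$\sum_eK_{e,i}^2\le M_i:=288\cdot2^im\lambda_i^2$ for all $i<L$.*
3. *On all but $m/100$ edges, both $Z_e^-$ and $Z_e^+$ are within $T\tau/3$ of $Tf(e)$.*

*Proof.* By (3) and (4), each of the three terms of $K_{e,i}$ is Poisson with mean at most $\lambda_i$. Since $\lambda_i\ge1$, we get $\mathbb E K_{e,i}^2\le18\lambda_i^2$. Similarly, $\mathbb EA_i\le|U_i|\lambda_i\le C_0\lambda|U|4^{-i}$. By Markov's inequality, each of the first two bounds fails at level $i$ with probability at most $2^{-i}/16$. These probabilities sum to at most $1/4$.

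We have $(1+5\gamma)^{-p}\ge1-5p\gamma$ and $(1-4\gamma)^{-p}\le1+8p\gamma$. So the means of $Z_e^\pm$ are within $T\tau/6$ of $Tf(e)$, and their variances are at most $2T$. By Chebyshev's inequality, a given edge violates the third condition with probability at most $144/(T\tau^2)\le1/200$. By Markov's inequality, more than $m/100$ edges do so with probability at most $1/2$. The total failure probability is less than 1. ∎

The encoder fixes such an outcome.

#### 6.3.2 Names and Queries

A *name* is a symbol associated with an item and with a vertex, called its *location*. The decoder knows the location of each name but not its item. If $a,b$ are names of the item $d$, we write $d(a,b)$ for the distance between their locations. We define $d(a,v)$ in the same way for a vertex $v$.

The decoder asks two kinds of queries. Each concerns a list of pairs of names that is determined by the earlier messages.

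- An *equality query* asks which pairs consist of two names of the same item.
- A *distance query* with threshold $\theta$ is asked only when every listed pair consists of names of one item. A valid answer marks each pair as long or short. A long pair must have $d(a,b)>\theta$, and a short pair must have $d(a,b)<(1+\gamma)\theta$.

**Claim 6.4.** *Consider a query with at most $N$ names and at most $M$ pairs, where $N\ge1$. There is a set of at most $2^{\Phi(\bar\rho N,M)}$ answers, depending only on the query and the locations, that always contains a valid answer.*

*Proof.* View the list as a multigraph on the names. The answer to an equality query is determined by a spanning forest of the pairs answered "yes". The forest has at most $N\le\bar\rho N$ edges, so (1) gives the bound.

For a distance query, all names in a connected component have the same item. Consider every way of assigning a configuration on $U$ to each component. Each assignment defines a partial vector, whose entry is 0 on pairs with $d\le\theta$, is 1 on pairs with $d\ge(1+\gamma)\theta$, and is $*$ otherwise.

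Suppose that these partial vectors shatter a set of pairs, and consider its part in a component with $s$ names. No pair in this part joins two equal locations. No two pairs have the same two locations, since they could not receive different values. So this part maps injectively to a $\gamma$-shattered simple graph on at most $\min\{s,n\}$ locations, and it has at most $\bar\rho s$ pairs.

Every shattered set thus has at most $\bar\rho N$ pairs. Apply Proposition 2.2, reading 1 as long and 0 as short. ∎

The encoder always answers from these sets.

#### 6.3.3 The Encoding

The encoding runs through stages $i=L,L-1,\dots,0$. A *token* is an ordered pair of names of one item. After stage $i$, the decoder holds a set of tokens for each edge $e=uv$, with at most one token per item. We maintain two invariants for every edge $e$ and every item $d$.

- **(I1)** If $e$ has a token $(a,b)$ of $d$, then $d(a,u_i)\le2t_i$, $\ d(b,v_i)\le2t_i$ and $d(a,b)>5t_i$.
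- **(I2)** If $e$ has no token of $d$, then $d(u_i,v_i)\le14t_i$.

At stage $L$ there are no tokens. The invariants hold because $u_L=v_L$. Each stage $i<L$ has four steps.

**Step 1: Creating names.** For each $x\in U_i$, the encoder sends the number of level-$i$ activations at $x$. Each activation $(d,x)$ receives two new names of $d$. Its *lower* name is located at $x$, and its *upper* name is located at $\varphi_i(x)$.

**Step 2: Grouping.** The *objects* of an edge $e=uv$ are its tokens from stage $i+1$, the level-$i$ activations at $u_i$, and the level-$i$ activations at $v_i$. By (I1), the item of each such token satisfies $d(u_{i+1},v_{i+1})>t_{i+1}$. So $e$ has at most $K_{e,i}$ objects.

Represent each object by one of its names. The decoder asks one equality query that lists, for every edge, all pairs of its objects. The list has at most $M_i$ pairs. The decoder can now group the objects of each edge by item.

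**Step 3: Forming candidates.** Consider a group on $e=uv$, with item $d$. The decoder chooses a name $a$ by the first rule that applies.

1. If the group contains an activation at $u_i$, take its lower name.
2. If the group contains a token, take the first name of the token.
3. Otherwise the group contains an activation at $v_i$. Take its upper name.

In the first case, $d(a,u_i)=0$. In the other two cases, $d(u_i,u_{i+1})\le t_i$. In the second case, (I1) gives $d(a,u_i)\le2t_{i+1}+t_i$. In the third case $a$ is located at $v_{i+1}$, and (I2) gives $d(a,u_i)\le14t_{i+1}+t_i$. Since $t_i=16t_{i+1}$, we always have $d(a,u_i)\le2t_i$.

The symmetric rules give a name $b$ with $d(b,v_i)\le2t_i$. The pair $(a,b)$ is the *candidate* of the group. There are at most $\sum_eK_{e,i}\le M_i$ candidates.

**Step 4: Pruning.** The decoder asks a distance query with threshold $5t_i$ on all candidates. The long candidates become the tokens of stage $i$, and the old tokens are discarded.

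Invariant (I1) holds by construction. To check (I2), suppose that $e$ has no new token of $d$. If its candidate was marked short, then $d(u_i,v_i)\le10t_i+4t_i$. If it had no candidate, then $e$ had no object of $d$, and so $d(u_i,v_i)\le14t_{i+1}+2t_i\le14t_i$.

**The output.** After stage 0, the decoder asks a distance query with threshold 1 on all tokens. Let $Z_e$ be the number of long tokens on $e$. The output is $z_e=Z_e/T$.

Recall that $t_0=\gamma$. By (I1), the item of a long token satisfies $d(e)>1-4\gamma$. Conversely, suppose that $d(e)>1+5\gamma$. By (I2), $e$ has a token $(a,b)$ of $d$. By (I1), $d(a,b)>1+\gamma$, so this token is marked long. Hence $Z_e^-\le Z_e\le Z_e^+$. The third part of Claim 6.3 now gives the required accuracy.

#### 6.3.4 Counting the Messages

The number of names that exist during stage $i$ is at most
$$2\sum_{j\ge i}A_j\le N_i:=64C_0\lambda|U|\,2^{-i}.$$
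Both $A_i$ and $|U_i|$ are at most $N_i/4$. So the message in Step 1, which consists of $|U_i|$ nonnegative integers with sum at most $N_i/4$, has at most $2^{N_i}$ possible values.

Each stage has two queries, and the final query obeys the same bounds as those of stage 0. The output is determined by the messages. Claim 6.4 therefore gives
$$\log|\mathcal Z|\le\sum_{i=0}^{L-1}\big(N_i+3\Phi(\bar\rho N_i,M_i)\big).$$
We have
$$\frac{M_i}{\bar\rho N_i}\le C\,2^{(10p+2)i}\,\frac{\lambda m}{\bar\rho|U|}.$$
So the $i$-th term of the sum is at most
$$C\bar\rho\lambda|U|\,2^{-i}\Big(i+\log\Big(2+\frac{\lambda m}{\bar\rho|U|}\Big)\Big)^2 .$$
Summing over $i$ proves Lemma 6.2. ∎

This completes the proof of Theorem 1.1.

## 7 Applications

By Theorem 1.1, it suffices to estimate the shattering density. Randomized labels give a convenient upper bound.

**Lemma 7.1.** *Suppose that there is a fixed rule for comparing two $b$-bit labels with the following property. Every configuration $d$ has a random labeling such that, for each pair with $d\le1$ or $d\ge1+\delta$, the rule identifies the correct case with probability at least $0.9$. Then $\rho(n,\delta)\le2b$ for all $n$.*

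*Proof.* Let $(V,E)$ be $\delta$-shattered. For each $F\subseteq E$, some labeling determines $F$ up to $|E|/10$ errors. Hence $2^{|E|}\le2^{b|V|}\,2^{0.47|E|}$. ∎

### 7.1 Doubling and Minor-Free Metrics

A metric has doubling dimension at most $\kappa$ if every ball can be covered by $2^\kappa$ balls of half the radius.

**Theorem 7.2.** *For every $p\ge1$, the class of all metrics of doubling dimension at most $\kappa$ has $\epsilon$-sparsifiers with $O_{p,\kappa}(n\epsilon^{-(\kappa+p+3)})$ edges. The class of shortest-path metrics of all edge-weighted $K_h$-minor-free graphs has $\epsilon$-sparsifiers with $O_{p,h}(n\epsilon^{-(h+p+4)})$ edges.*

*Proof.* In the doubling case, take a maximal $\delta/8$-separated set $Y$ of the placed points. Let $\pi(v)$ be a point of $Y$ nearest to $v$. A ball of radius 2 contains at most $J=\lceil(128/\delta)^\kappa\rceil$ points of $Y$. Hash $Y$ uniformly and independently into $\{1,\dots,10J\}$.

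The label of $v$ contains the hash of $\pi(v)$ and the set of hashes of all points of $Y$ within distance $1+\delta/2$ of $\pi(v)$. This takes $O(J)$ bits. Declare $uv$ short if the hash of $\pi(u)$ belongs to the set stored by $v$. A pair with $d\le1$ is always declared short. A pair with $d\ge1+\delta$ is declared short with probability at most $1/10$.

In the minor-free case, we use the weak coloring theorem of Bourneuf and Pilipczuk [BP25]. For $0<\eta<1$, it provides a totally ordered partition of any edge-weighted $K_h$-minor-free graph into parts of diameter at most $\eta$, such that each part *reaches* at most $J=O_h(\eta^{-h})$ parts. Here $P$ reaches $Q$ if some path of length at most 1 from $P$ to $Q$ meets no part earlier than $Q$.

Take $\eta=\delta/8$ and hash the parts into $\{1,\dots,10J^2\}$. For each part $Q$ reached by the part of $v$, the label of $v$ stores the hash of $Q$ and the distance from $v$ to $Q$, rounded up to a multiple of $\eta$. This takes $O_h(\delta^{-(h+1)})$ bits. Declare $uv$ short if the two labels share a hash whose two distances sum to at most $1+2\eta$.

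If $d(u,v)\le1$, the earliest part met by a shortest path certifies that the pair is short. If the pair is declared short without a hash collision, then $d(u,v)\le1+3\eta<1+\delta$. A collision has probability at most $1/10$.

In both cases, apply Lemma 7.1 and Theorem 1.1(b). ∎

### 7.2 Finite Metrics

The next theorem sparsifies the separation cost of metric labeling over any given label metric.

**Theorem 7.3.** *Every metric space with $N\ge2$ points has $\epsilon$-sparsifiers with $O_p(n\log N\cdot\epsilon^{-(p+3)})$ edges. For $N\ge4$ and $n\ge2\log N$, some space with at most $N$ points requires $\Omega(n\log N)$ edges at $\epsilon=1/8$.*

*Proof.* Let a shattered graph have $s$ vertices and $M$ edges. There are $N^s$ placements. As the threshold varies, each placement produces at most $M+1\le2^s$ sets of short edges. Thus $\rho(n,\delta)\le\log N+1$ for every $\delta$.

For the lower bound, put $s=\lfloor\log N\rfloor-1$. Take as points the elements and the subsets of $\{1,\dots,s\}$. Put each element at distance 1 from the subsets containing it, and put all other pairs of distinct points at distance 2. This space 1-shatters $K_{s,s}$, so Theorem 1.1(a) applies. ∎

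### 7.3 Products and Schatten Classes

**Theorem 7.4.** *If $\mathcal X$ is sparsifiable, then so are the class of its finite $\ell_q$-products, for $1\le q<\infty$, and the class of its snowflakes $(X,d^\theta)$, for $0<\theta\le1$. In contrast, for each $1\le q<\infty$ with $q\ne2$, there is $\epsilon_q>0$ such that the Schatten class $S_q$ has $s_p(n,\epsilon_q)=\Omega_q(n^2)$ for all $p\ge1$.*

*Proof.* A sparsifier for $\mathcal X$ with exponent $q$ is also one for its $\ell_q$-products with exponent $q$. Corollary 1.2 then gives every other exponent. Taking snowflakes does not increase the shattering density.

For $S_q$, use the Pauli matrices $X_i,Z_i$ on qubits $0,1,\dots,s$, and normalize the norm so that the identity has norm 1. Put
$$a_i=Z_i\quad(1\le i\le s),\qquad b_A=Z_0\prod_{i\in A}X_i\quad(A\subseteq\{1,\dots,s\}).$$
If $i\in A$, the two matrices anticommute, so $(a_i-b_A)^2=2I$ and $\|a_i-b_A\|_q=\sqrt2$. If $i\notin A$, they commute and their product is traceless. Then half the singular values of $a_i-b_A$ are 2 and the rest are 0, so the norm is $2^{1-1/q}$.

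Hence every $K_{s,s}$ is $\delta$-shattered with $1+\delta=2^{|1/2-1/q|}$. Apply Theorem 1.1(a). ∎

The line is doubling. Therefore every iterated space $\ell_{q_1}(\ell_{q_2}(\cdots\ell_{q_j}))$ with finite exponents is sparsifiable, with bounds independent of the dimensions. The statement about snowflakes extends all our positive results to $0<p<1$.

### 7.4 Multicommodity Demands

Let $G$ be a connected undirected network. A *demand* $w$ assigns a nonnegative amount to each pair among $k$ terminals. Pairs with positive demand are its *commodities*. For positive capacities $c$, let $\mathrm{cong}(w,c)$ be the least congestion of a fractional routing of $w$.

**Theorem 7.5.** *Suppose that $G$ has $m\ge16$ edges. Every demand $w$ can be reweighted to a demand $w'$ that uses $O(k\sqrt{m\log\log m}\cdot\epsilon^{-5})$ of its commodities and satisfies*
$$|\mathrm{cong}(w',c)-\mathrm{cong}(w,c)|\le\epsilon\cdot\mathrm{cong}(w,c)\quad\text{for all capacities }c.$$
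*If $G$ is $K_h$-minor-free, then $O_h(k\epsilon^{-(h+5)})$ commodities suffice. For $2\sqrt m\le k\le m/4$ and $\epsilon=1/8$, some demand on a network with at most $m$ edges requires $\Omega(k\sqrt m)$ commodities.*

*Proof.* For edge lengths $\ell$, let $d_\ell$ be the shortest-path metric and put $\mathcal E_w(\ell)=\sum w_{uv}d_\ell(u,v)$. Linear programming duality and shortest-path routing give
$$\mathrm{cong}(w,c)=\sup_\ell\frac{\mathcal E_w(\ell)}{\langle c,\ell\rangle},\qquad \mathcal E_w(\ell)=\inf_c\ \mathrm{cong}(w,c)\,\langle c,\ell\rangle .$$
So preserving congestion for all capacities is equivalent to preserving $\mathcal E_w(\ell)$ for all lengths. By continuity, zero lengths may be included. The minor-free bound now follows from Theorem 7.2.

For general $G$, let $\mathcal X$ consist of the metrics $d_\ell$. Consider a $\delta$-shattered graph with $s$ vertices and $M$ edges, and scale each threshold to 1. Cap the lengths in $G$ at 2, and round them up to numbers of the form $\frac{\delta}{4m}(1+\delta/4)^i$ with integer $i\ge0$. A distance at most 1 becomes at most $1+\delta/2$. A distance at least $1+\delta$ remains at least $1+\delta$.

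There are $J=O(\delta^{-1}\log(m/\delta))$ possible rounded lengths, so $2^M\le J^m(m+1)^s$. Together with $M\le s^2$, this gives
$$M/s\le\sqrt{m\log J}+\log(m+1)=O\big(\sqrt{m\log\log m}\cdot\delta^{-1/2}\big).$$
Theorem 1.1(b) with $p=1$ proves the upper bound.

For the lower bound, put $s=\lfloor\sqrt{m/2}\rfloor$. Take a *core* $K_{s,s}$, a *hub* vertex, and $\lfloor k/(2s)\rfloor$ groups of $2s$ terminals. Join each group to the core by a perfect matching, and join every terminal to the hub. There are at most $s^2+2k\le m$ edges. Within each group, place a unit demand on every pair of terminals attached to opposite sides of the core.

Fix a group. Give its matching edges length 0 and its hub edges length 10, and do the opposite for all other groups. Give each core edge length 1 or 2. The commodities of the other groups now cost nothing. Each commodity of the fixed group costs the length of its own core edge.

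With all core lengths equal to 1, we see that the group's total new demand is at most $\frac98s^2$. Suppose that $t$ of its commodities are kept. Giving their core edges length 1 and all other core edges length 2 shows that $\frac98s^2\ge\frac78\cdot2(s^2-t)$. Hence $t\ge s^2/3$. Summing over the groups gives $\Omega(ks)$ commodities. ∎

## 8 Conclusions and Open Questions

A class of metric spaces has sparsifiers with $n\cdot\mathrm{poly}(1/\epsilon)$ edges exactly when its shattering density is polynomially bounded. This gives one test for all exponents and all edge weights.

Three questions remain. First, our partial colorings optimize over all configurations, and we do not know when they can be found in polynomial time. Second, the exponent of $1/\epsilon$ is not optimal, already for the line with $p=2$. Third, Naor's problem can also be asked with a fixed constant error factor in place of $1\pm\epsilon$. That weaker property holds for every bi-Lipschitz image of a sparsifiable space, but we have not characterized it. Is it equivalent to bounded shattering density at one sufficiently large gap?

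## Appendix A: Proof of Proposition 2.2

We follow [AHHM21]. The *strength* of a set $\mathcal Q$ of partial vectors is the number of coordinate sets that it shatters. A nonempty set has strength at least 1, since it shatters the empty set.

Let $\mathcal Q_{i,b}$ consist of the members of $\mathcal Q$ whose $i$-th entry is $b$. Neither $\mathcal Q_{i,0}$ nor $\mathcal Q_{i,1}$ shatters a set containing $i$. If both shatter $S$, then $\mathcal Q$ shatters both $S$ and $S\cup\{i\}$. So the strength of $\mathcal Q$ is at least the sum of the strengths of these two subsets.

Given $x\in\mathcal P$, start with $\mathcal Q=\mathcal P$ and scan the coordinates in order. At coordinate $i$, let $b\in\{0,1\}$ maximize the strength of $\mathcal Q_{i,b}$, breaking ties toward 0. If $x_i=1-b$, output $1-b$, record $i$, and replace $\mathcal Q$ by $\mathcal Q_{i,1-b}$. Otherwise, output $b$.

The output agrees with $x$ wherever $x_i\ne*$, and it is determined by the set of recorded coordinates. The set $\mathcal Q$ always contains $x$, and each record at least halves its strength. By (1), there are at most $k=D\log(3+3M/D)$ records. Applying (1) again and using $k\ge D$, the number of outputs is at most $(3+3M/k)^k\le2^{\Phi(D,M)}$. ∎
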